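\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Haagerup Property, Pivotal Sites and Surjunctivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}{\small {\bf Abstract:} We prove that every countable group with the Haagerup property satisfies Gottschalk's surjunctivity conjecture, Kaplansky's direct finiteness conjecture over every division ring, and L\"uck's determinant conjecture. If the group is infinite, its Bernoulli shifts are classified up to isomorphism by their base entropy. These statements are known for sofic groups. Our proofs use no finite approximation of the group, and they apply for instance to Thompson's groups $F$, $T$, $V$ and to all groups acting properly on CAT(0) cube complexes.

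The proofs rest on a new characterization through percolation. A countable group has the Haagerup property if and only if it carries a random height function with stationary increments whose sublevel sets have the following property: every increasing event with finite witnesses and a finite threshold is triggered by a single pivotal site.}
\end{quote}

\section{\bf Introduction and Main Results}

Let $\Gamma$ be a countably infinite group with identity $o$. This article uses percolation to study four properties of $\Gamma$, each of which holds for finite groups by a counting or integrality argument.

\begin{itemize}
\item[(E)] {\em Entropy.} For every standard probability space $(L,\lambda)$, every countable generating partition of the Bernoulli shift $(L^\Gamma,\lambda^\Gamma)$ has Shannon entropy at least $H(\lambda)$. Here $H(\lambda)=\infty$ if $\lambda$ is not purely atomic. In other words, the Rokhlin entropy of the shift equals $H(\lambda)$.
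\item[(S)] {\em Surjunctivity} (Gottschalk \cite{Go73}). For every finite set $L$, every injective, continuous, equivariant map $L^\Gamma\to L^\Gamma$ is surjective.
\item[(F)] {\em Stable finiteness} (Kaplansky \cite{Ka69}). For every division ring $D$ and all $A,B\in M_n(D[\Gamma])$, $AB=1$ implies $BA=1$. The case $n=1$ is called direct finiteness.
\item[(D)] {\em The determinant property} (L\"uck \cite[Chapter 13]{Lu02}). Every matrix over $\Z[\Gamma]$ has Fuglede--Kadison determinant at least $1$ (see Section \ref{sec-dim}).
\end{itemize}

The general method for proving these properties has been to approximate $\Gamma$ by finite graphs and to count there. Groups which admit such approximations are called {\em sofic}.

\begin{theoremA}
Sofic groups satisfy {\rm(E)} \cite{B10,KL11}, {\rm(S)} \cite{Gr99,W00}, {\rm(F)} \cite{ES04} and {\rm(D)} \cite{ES05}.
\end{theoremA}

This method does not reach all groups. Non-sofic groups have recently been announced, even among torsion-free hyperbolic groups \cite{LM26}. It is therefore natural to look for other hypotheses which imply the four properties.

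Like soficity, the {\em Haagerup property} is shared by amenable groups and free groups. It implies the Baum--Connes conjecture \cite{HK01}, but it is not known to imply soficity. Answering a question from a program of Lyons \cite{L00}, Mukherjee and Recke \cite{MR23} characterized it, for finitely generated groups, by the existence of invariant percolations with large marginals and vanishing two-point function. They also pointed out that the property had so far found little use in probability on groups.

\subsection{Outline of Main Results and Methods.}
We show that percolation on a Haagerup group can replace counting on finite graphs.
\begin{itemize}
\item[(A)] We characterize the Haagerup property by the existence of a monotone family of site percolations in which thresholds are always caused by pivotal sites (Theorem \ref{thm-pivotal}).
\item[(B)] For this family Russo's formula is exact, even for functions of infinitely many sites (Corollary \ref{cor-russo}). By mass transport, this gives a Pinsker-type inequality which applies to both entropy and dimension (Theorem \ref{thm-pinsker}).
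\item[(C)] All four properties follow from this inequality (Theorem \ref{thm-main}).
\end{itemize}

\subsection{The Haagerup Property and Pivotal Sites.}
A {\em height function} on a countable group $\Gamma$ is a random injective map $h\colon\Gamma\to\R$ with $h(o)=0$ such that, for every $\gamma\in\Gamma$, the map $g\mapsto h(\gamma g)-h(\gamma)$ has the same law as $h$. Its sublevel sets $\omega_t=\{g: h(g)\le t\}$ form an increasing family of site percolations, and the infinite measure $\int_\R\P[\omega_t\in\cdot\,]\,dt$ is $\Gamma$-invariant.

Let $\cF$ be a nonempty family of nonempty finite subsets of $\Gamma$, called {\em witnesses}. The increasing event that $\omega_t$ contains a witness has the {\em threshold}
\[
T_\cF(h)=\inf_{K\in\cF}\ \max_{g\in K}h(g)\in[-\infty,\infty).
\]
We call $h$ {\em pivotal} if, for every deterministic $\cF$, almost surely this infimum is either attained or equal to $-\infty$. When it is attained, the event holds at the threshold, and it fails after removing the unique site of that height.

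\begin{theorem}[{\bf Pivotal Sites and the Haagerup Property}]\label{thm-pivotal}
A countable group has the Haagerup property if and only if it admits a pivotal height function.
\end{theorem}

\begin{remark}[{\bf Comparison with Bernoulli Percolation}]
Independent labels do not have this property. For example, bond percolation on a Cayley graph of an infinite Kazhdan group has no unique infinite cluster at the uniqueness threshold $p_u$ \cite{LS99,MR23}, and $p_c<p_u$ \cite{O26}. Hence for some $g$, with positive probability, $o$ and $g$ lie in distinct infinite clusters at $p_u$ and are connected at every $p>p_u$. No single edge causes this connection. Theorem \ref{thm-pivotal} says that the Haagerup property is exactly what is needed to remove all transitions of this kind.
\end{remark}

\subsection{Entropy, Surjunctivity and Group Rings.}
The following is our main result.

\begin{theorem}[{\bf Consequences of the Haagerup Property}]\label{thm-main}
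Let $\Gamma$ be a countably infinite group with the Haagerup property. Then $\Gamma$ satisfies {\rm(E)}, {\rm(S)}, {\rm(F)} and {\rm(D)}. Two Bernoulli shifts over $\Gamma$ are isomorphic if and only if their bases have the same Shannon entropy.

The same conclusions hold if $\Gamma$ has an amenable normal subgroup $M$ such that $\Gamma/M$ has the Haagerup property.
\end{theorem}

That equal base entropies give isomorphic shifts is known for all countably infinite groups. This is a theorem of Seward \cite{S22}, which completes work of Ornstein, Stepin and Bowen. The new direction is that the base entropy is an invariant.

\begin{remark}[{\bf Concrete Examples}]
Theorem \ref{thm-main} applies to Thompson's groups $F$, $T$ and $V$ \cite{F03}. It also applies to every group with a metrically proper action on a CAT(0) cube complex (see \cite{CCJJV01}), in particular to the simple lattices in products of trees of Burger and Mozes \cite{BM00}. We know of no proof that Thompson's groups or the Burger--Mozes groups are sofic, and of no earlier proof of (E) or (S) for them.
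\end{remark}

\subsection{Ideas of the Proofs.}
Let $Y$ be a finite-range function of an i.i.d.\ process $X$, and suppose that $X$ can be recovered from $Y$. Reveal the symbols $Y_g$ in an invariant random order, and credit each with the information it adds about $X_o$. If the credits sum to $H(X_o)$, a mass transport gives $H(X_o)\le H(Y_o)$. The difficulty is that in a dense order, information can arrive at a moment when no symbol is revealed. Pivotality excludes this.

To construct a pivotal height function, we sum independent Gaussian fields whose covariances are close to $1$ on large finite sets and vanish at infinity. One can then raise all far-away heights by $1$, relative to the origin, while hardly changing the law. A threshold which is not attained rises together with the far-away heights. This is impossible for a finite random variable.

\subsection{Background and Related Work.}
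The sum defining our height function is the Gaussian form of a construction of Akemann and Walter \cite{AW81}. The shift of small cost is in the spirit of the Mermin--Wagner argument as given by Pfister \cite{P81}. Removing a discontinuous transition by means of a slowly varying parameter resembles spatial coupling in coding theory \cite{KRU11}.

Entropy with respect to a random past goes back to Kieffer \cite{Ki75}; see also \cite{AMR21}. Seward \cite{S19} showed that (E) implies (S) and direct finiteness over fields. We deduce (S) and (F) directly, which also covers division rings. The proof of (D) uses a Szeg\H{o} formula for random orders, which stems from Arveson's work \cite{A67}; see also Austin \cite{Au24}. We include a proof of the version we need. For the relation between determinants and entropy on sofic groups, see Hayes \cite{H16}.

\subsection{Organization of the Article.}
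Section \ref{sec-prel} fixes notation. Section \ref{sec-pivotal} proves Theorem \ref{thm-pivotal}, and Section \ref{sec-pinsker} proves the Pinsker inequality. Section \ref{sec-appl} proves Theorem \ref{thm-main} and ends with two questions.

\section{\bf Preliminaries}\label{sec-prel}

\subsection{The Haagerup Property.}
A countable group has the Haagerup property if and only if it admits positive definite functions $\varphi_j$ with $\varphi_j(o)=1$ which vanish at infinity and converge pointwise to $1$ \cite[Theorem 2.1.1]{CCJJV01}. Pass to a subsequence of $|\varphi_j|^2$ and add $\1_{\{o\}}$ as a first term. This gives positive definite functions $\tau_j\colon\Gamma\to[0,1]$ with
\begin{equation}\label{eq-tau}
\tau_1=\1_{\{o\}},\qquad \tau_j(o)=1,\qquad \tau_j\in C_0(\Gamma),\qquad \sum_{j\ge1}\bigl(1-\tau_j(g)\bigr)<\infty\quad\text{for all } g.
\end{equation}
For finitely generated groups one may take the two-point functions of the percolations in \cite{MR23}.

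\subsection{Invariant Random Orders and Mass Transport.}
An {\em invariant random order} is a random linear order on $\Gamma$ whose law is invariant under left multiplication. We write $P_g=\{k:k<g\}$ for the past of $g$. A height function induces such an order, with $P_g=\{k:h(k)<h(g)\}$.

If $f(a,g)\ge0$ are random variables such that $\E f(\gamma a,\gamma g)$ does not depend on $\gamma$, then $\E f(o,g)=\E f(g^{-1},o)$. Summing over $g$ gives the {\em mass-transport principle} \cite{BLPS99}:
\[
\E\sum_g f(o,g)=\E\sum_a f(a,o).
\]

\subsection{Rank Functions.}\label{sec-rank}
Consider formal symbols $x_g$ and $y_g$ for $g\in\Gamma$, on which $\Gamma$ acts by left multiplication of the index. For $\omega\subset\Gamma$ put $x_\omega=\{x_g:g\in\omega\}$, and define $y_\omega$ likewise. A {\em rank function} is an invariant, increasing, submodular function $\rho$ from finite sets of symbols to $[0,\infty)$, with $\rho(\emptyset)=0$. For finite $U$ and arbitrary $W$ let
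\[
\rho(U\mid W)=\inf\bigl\{\rho(U\cup K)-\rho(K): K\subset W\text{ finite}\bigr\}.
\]
The difference on the right decreases in $K$, so the infimum is its limit along any exhaustion of $W$. Thus $\rho(U\mid W)$ decreases in $W$, and the chain rule holds:
\begin{equation}\label{eq-chain}
\rho(U\cup U'\mid W)=\rho(U\mid W)+\rho(U'\mid W\cup U).
\end{equation}
We call $\rho$ {\em local} if there is a finite set $S\subset\Gamma$ such that
\begin{equation}\label{eq-local}
\rho\bigl(x_o\mid x_{\Gamma\setminus\{o\}}\cup y_{\Gamma\setminus S}\bigr)=\rho(x_o).
\end{equation}

The main example is entropy. Let $(X_g)$ be i.i.d.\ with finitely many values, and let $Y_g=\phi\bigl((X_{gk})_{k\in S^{-1}}\bigr)$ for some function $\phi$. Assign to a set of symbols the joint Shannon entropy of the corresponding variables. This is a rank function, and by martingale convergence $\rho(\cdot\mid\cdot)$ is conditional entropy. It is local, because $Y_g$ does not involve $X_o$ when $g\notin S$. If the conditioning set depends on a random order, the conditional entropy is always computed with the order held fixed.

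\subsection{Dimension and Determinant.}\label{sec-dim}
We recall the definitions from \cite{Lu02}; real scalars suffice for our purposes. Let $I=\Gamma\times\{1,\dots,n\}$ and $J=\Gamma\times\{1,\dots,m\}$. A bounded equivariant operator $Q$ on $\ell^2(J)$ has the trace $\tr Q=\sum_j\langle Q\delta_{(o,j)},\delta_{(o,j)}\rangle$, and similarly on $\ell^2(I)$. The dimension $\dim_\Gamma W$ of a closed invariant subspace $W$ is the trace of the orthogonal projection onto it.

Let $A$ be an $m\times n$ matrix over $\Z[\Gamma]$. For $z=(g,j)\in J$, let $a_z\in\ell^2(I)$ be $g$ times the $j$-th row of $A$. Let $R\colon\ell^2(J)\to\ell^2(I)$ be the bounded operator with $R\delta_z=a_z$, and let $\mu$ be the spectral measure of $Q=R^*R$ with respect to $\tr$. The Fuglede--Kadison determinant is defined by
\[
\log\det A=\frac12\int_{(0,\infty)}\log s\,d\mu(s)\in[-\infty,\infty).
\]
Let $V$ be the closed span of the vectors $a_z$, and put $r=\mu((0,\infty))$. Then $\dim_\Gamma V=r$ and $\dim_\Gamma V^\perp=n-r$.

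\section{\bf Haagerup Property and Pivotal Sites}\label{sec-pivotal}

\subsection{Thresholds Which Are Not Attained.}
Fix a family of witnesses $\cF$ and write $T=T_\cF$. The functional $T$ is defined on all functions $f\colon\Gamma\to\R$. It is Borel and increasing, and $T(f+c)=T(f)+c$ for constants $c$.

\begin{lemma}\label{lem-det}
Suppose that $T(f)$ is finite and not attained. Let $u\colon\Gamma\to[0,1]$ vanish at infinity. Then
\[
\lim_{s\downarrow0}\frac{T(f-su)-T(f)}{s}=0.
\]
\end{lemma}

\begin{proof}
Put $t=T(f)$ and fix $\varepsilon>0$. The set $B=\{u>\varepsilon\}$ is finite. Hence there is $s_0>0$ such that $f$ takes no value in $(t,t+s_0]$ on $B$.

Let $0<s\le s_0$ and $K\in\cF$. Since the infimum is not attained, some $g\in K$ has $f(g)>t$. If $g\in B$, then $f(g)-su(g)>t+s_0-s\ge t$. If $g\notin B$, then $f(g)-su(g)>t-\varepsilon s$. Therefore $t-\varepsilon s\le T(f-su)\le t$.
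\end{proof}

\subsection{Construction of a Pivotal Height Function.}
Suppose that $\Gamma$ has the Haagerup property, and take $\tau_j$ as in \eqref{eq-tau}. Let $\xi_1,\xi_2,\dots$ be independent centered Gaussian fields on $\Gamma$ with $\E[\xi_j(g)\xi_j(k)]=\tau_j(g^{-1}k)$. Define
\begin{equation}\label{eq-h}
h(g)=\sum_{j\ge1}\bigl(\xi_j(g)-\xi_j(o)\bigr).
\end{equation}
The terms are independent and centered, and their variances $2(1-\tau_j(g))$ are summable, so the series converges a.s. The increments of $h$ are stationary because each $\xi_j$ is stationary. For $g\ne k$, the variable $h(g)-h(k)$ is Gaussian with variance at least $2$, so $h$ is a.s.\ injective. Thus $h$ is a height function.

Put $Z_j=\xi_j(o)$ and $\xi_j'=\xi_j-Z_j\tau_j$. The $Z_j$ are independent standard Gaussian variables. They are uncorrelated with the family $\xi'=(\xi_j')$, hence independent of it. We take $(Z,\xi')$ as the coordinates of our probability space.

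For $n\ge1$ and $s\in[0,1]$, let $\theta_{n,s}$ subtract $s/n$ from each of $Z_1,\dots,Z_n$ and leave all other coordinates unchanged. This map preserves the set on which the series \eqref{eq-h} converge, and
\begin{equation}\label{eq-shift}
h\circ\theta_{n,s}=h-su_n+s,\qquad\text{where } u_n=\frac1n\sum_{j=1}^n\tau_j.
\end{equation}
The function $u_n$ takes values in $[0,1]$ and vanishes at infinity.

\begin{lemma}\label{lem-shift}
Every bounded random variable $\Phi$ satisfies
\[
\lim_{n\to\infty}\ \sup_{s\in[0,1]}\E\,\bigl|\Phi\circ\theta_{n,s}-\Phi\bigr|=0.
\]
\end{lemma}

\begin{proof}
The image of $\P$ under $\theta_{n,s}$ has the density $\exp\bigl(-\frac sn\sum_{j\le n}Z_j-\frac{s^2}{2n}\bigr)$, whose second moment is $\e^{s^2/n}\le\e$. By Cauchy--Schwarz, $\|\Psi\circ\theta_{n,s}\|_1\le\sqrt{\e}\,\|\Psi\|_2$ for every $\Psi\in L^2$. It therefore suffices to prove the claim for a set of functions with dense linear span in $L^2$.

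Take products of a bounded Lipschitz function of finitely many $Z_j$ and a bounded measurable function of $\xi'$. For such a product, $|\Phi\circ\theta_{n,s}-\Phi|=O(1/n)$ uniformly in $s$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm-pivotal}, existence}]
Let $E$ be the event that $T(h)$ is finite and not attained. We must show that $\P[E]=0$.

On the event $\{T(h)>-\infty\}$, consider the function
\[
\chi_n(s)=T(h\circ\theta_{n,s})=T\bigl(h+s(1-u_n)\bigr),\qquad s\in[0,1].
\]
It is nondecreasing and $1$-Lipschitz, since $0\le1-u_n\le1$. By \eqref{eq-shift} and Lemma \ref{lem-det}, its right derivative equals $1$ at every $s<1$ with $\1_E\circ\theta_{n,s}=1$. Consequently,
\[
T(h\circ\theta_{n,1})-T(h)\ \ge\ \int_0^1\1_E\circ\theta_{n,s}\,ds.
\]
Let $n\to\infty$. By Lemma \ref{lem-shift}, the right side converges to $\1_E$ in $L^1$. The same lemma, applied to $\Phi=\arctan T(h)$, shows that the left side converges to $0$ in probability on $\{T(h)>-\infty\}$. Hence $\P[E]=0$.
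\end{proof}

\subsection{The Converse.}
This direction is not needed for Theorem \ref{thm-main}. We use Koml\'os's theorem \cite{Ko67}: an $L^1$-bounded sequence of random variables has a subsequence such that the Ces\`aro means of every further subsequence converge a.s.

\begin{proof}[{\bf Proof of Theorem \ref{thm-pivotal}, converse}]
Let $h$ be pivotal. The functions $g\mapsto\E\,\e^{-|h(g)|/j}$ are positive definite, by stationarity of the increments, and converge pointwise to $1$ as $j\to\infty$. It suffices to show that they vanish at infinity, that is, that $|h(g)|\to\infty$ in probability as $g\to\infty$.

Suppose not. Then there are distinct $g_1,g_2,\dots$ and $C<\infty$ with $\inf_k\P[|h(g_k)|\le C]>0$. By Koml\'os's theorem and a diagonal argument, we may assume that the empirical measures $\nu_N=\frac1N\sum_{k\le N}\delta_{h(g_k)}$ a.s.\ converge weakly on $[-\infty,\infty]$. Their limit $\nu$ satisfies $\E\,\nu([-C,C])>0$.

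For $q\in(0,1]$, let $\kappa_N(q)$ be the $\lceil qN\rceil$-th smallest of $h(g_1),\dots,h(g_N)$. This is the minimum of $\max_Kh$ over all $K\subset\{g_1,\dots,g_N\}$ with $|K|\ge qN$. For any sequence of distinct group elements, pivotality rules out the following:
\begin{itemize}
\item[$(*)$] for some deterministic sequences $N_k$ and $q_k$, with positive probability $\kappa_{N_k}(q_k)$ has a finite limit and exceeds it strictly for all large $k$.
\end{itemize}
Indeed, take as witnesses the above sets $K$ for all $(N_k,q_k)$ with $k\ge k_0$. If $(*)$ holds and $k_0$ is large, then with positive probability the threshold is finite and not attained. We now derive $(*)$ in each of two cases.

\smallskip
{\em Case 1: a.s.\ $\nu$ has no atom in $\R$.} Then $G(t)=\nu([-\infty,t])$ is continuous on $\R$, and with positive probability it is not constant. By Fubini's theorem there is $q\in(0,1)$ such that, on an event $E'$ of positive probability, $G(t)=q$ has a unique real solution $t_0$. On $E'$ we have $\nu_N([-\infty,t_0])\to q$. Put $q_k=q+1/k$ for large $k$, and choose $N_k\to\infty$ with
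\[
\P\bigl[E',\ \nu_{N_k}([-\infty,t_0])\ge q_k\bigr]\le2^{-k}.
\]
By Borel--Cantelli, a.s.\ on $E'$ we have $\kappa_{N_k}(q_k)>t_0$ for all large $k$. Since $G(t)>q$ for $t>t_0$, we also have $\kappa_{N_k}(q_k)\to t_0$. This is $(*)$.

\smallskip
{\em Case 2: $\beta=\E\sum_{t\in\R}\nu(\{t\})^2$ is positive.} For every $\varepsilon>0$, weak convergence and Fatou's lemma give
\[
\liminf_{N\to\infty}\frac1{N^2}\sum_{k,l\le N}\P\bigl[|h(g_k)-h(g_l)|<\varepsilon\bigr]\ge\beta.
\]
As $h$ is injective, some $\gamma=g_k^{-1}g_l$ satisfies $\P[0<h(\gamma)<\varepsilon]\ge\beta/3$. No fixed $\gamma$ does so for all $\varepsilon$. We thus obtain distinct $\gamma_j$ and numbers $\varepsilon_j\downarrow0$ with $\P[0<h(\gamma_j)<\varepsilon_j]\ge\beta/3$.

After passing to a subsequence, the Ces\`aro means of $\1\{h(\gamma_j)\le0\}$ and of $\1\{h(\gamma_j)<\varepsilon_j\}$ converge a.s., to limits $a\le b$ with $\E[b-a]\ge\beta/3$. Choose a rational $q$ with $\P[a<q<b]>0$. On this event, the quantiles $\kappa_N(q)$ formed from the sequence $(\gamma_j)$ are eventually positive and converge to $0$. This is again $(*)$.
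\end{proof}

\subsection{An Exact Russo Formula.}

\begin{cor}\label{cor-russo}
Let $h$ be pivotal. Let $F$ be a bounded, nonnegative function on subsets of $\Gamma$ such that $F(\omega)=\sup\{F(K):K\subset\omega\text{ finite}\}$ for all $\omega$. Suppose that $F(\Gamma\setminus S)=0$ for some finite set $S$. Then a.s.
\[
F(\Gamma)=\sum_{g\in\Gamma}\bigl(F(P_g\cup\{g\})-F(P_g)\bigr).
\]
\end{cor}

\begin{proof}
Since $F$ is increasing, the intervals $[F(P_g),F(P_g\cup\{g\}))$ are disjoint subsets of $[0,F(\Gamma)]$. By Fubini's theorem, it suffices to show that each fixed $a\in(0,F(\Gamma))$ a.s.\ lies in one of them.

Let $\cF$ consist of the finite sets $K$ with $F(K)>a$. This family is nonempty and each of its members meets $S$, so $T_\cF(h)\ge\min_Sh>-\infty$. Hence the threshold is a.s.\ attained at some $K$. Let $g$ be the highest point of $K$. Then $F(P_g\cup\{g\})\ge F(K)>a$. No finite subset of $P_g$ is a witness, so $F(P_g)\le a$.
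\end{proof}

\section{\bf A Pinsker Inequality}\label{sec-pinsker}

We call an invariant random order a {\em Pinsker order} if every local rank function satisfies
\begin{equation}\label{eq-pinsker}
\rho(x_o)\ \le\ \E\,\rho(y_o\mid y_{P_o})+\E\,\rho(x_o\mid x_{P_o}\cup y_\Gamma).
\end{equation}
For entropy on $\Z$ with its usual order, this is one half of Pinsker's formula.

\subsection{Groups with the Haagerup Property.}

\begin{theorem}[{\bf Pivotal Orders are Pinsker Orders}]\label{thm-pinsker}
The order induced by a pivotal height function is a Pinsker order.
\end{theorem}

\begin{proof}
Let $P'_a$ denote the past of $a$ in an independent copy of the order. For $a,g\in\Gamma$, put $W=x_{P_a'}\cup y_{P_g}$ and
\begin{equation}\label{eq-flow}
f(a,g)=\rho(x_a\mid W)-\rho(x_a\mid W\cup\{y_g\})=\rho(y_g\mid W)-\rho(y_g\mid W\cup\{x_a\}).
\end{equation}
The two expressions agree by \eqref{eq-chain}. The function $f$ is nonnegative, and its law is invariant under the diagonal action of $\Gamma$.

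{\em Mass sent.} Fix the second order and set
\[
F(\omega)=\rho(x_o)-\rho(x_o\mid x_{P_o'}\cup y_\omega).
\]
This function is bounded and nonnegative, and it is the supremum of its values on finite subsets. By \eqref{eq-local}, $F(\Gamma\setminus S)=0$. Since $h$ is independent of the second order, Corollary \ref{cor-russo} applies. With the first expression in \eqref{eq-flow}, it gives a.s.
\[
\sum_gf(o,g)=F(\Gamma)=\rho(x_o)-\rho(x_o\mid x_{P'_o}\cup y_\Gamma).
\]

{\em Mass received.} The function $G(\omega)=\rho(y_o\mid x_\omega\cup y_{P_o})$ is nonnegative and decreasing. By the second expression in \eqref{eq-flow}, $f(a,o)$ is the length of the interval $[G(P_a'\cup\{a\}),G(P_a'))$. These intervals are disjoint subsets of $[0,G(\emptyset)]$, so
\[
\sum_af(a,o)\le\rho(y_o\mid y_{P_o}).
\]
The mass-transport principle now gives \eqref{eq-pinsker}, because $P_o'$ and $P_o$ have the same law.
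\end{proof}

\subsection{Amenable Kernels.}

\begin{prop}\label{prop-kernel}
Let $M$ be an amenable normal subgroup of $\Gamma$ such that $\Gamma/M$ has the Haagerup property. Then $\Gamma$ has a Pinsker order.
\end{prop}

\begin{proof}
Order the cosets of $M$ by a pivotal height function on $\Gamma/M$, and order each coset by independent uniform labels. Let $\Lambda_g$ be the union of the cosets below $gM$. Let $P'_a$ again refer to an independent copy of the order.

By the Ornstein--Weiss theorem \cite{OW80}, there is an $M$-invariant random sequence of successively coarser partitions of $M$ into finite sets, such that any two points eventually share a class. Place independent copies of this sequence on the cosets, independently of both orders. Write $C_k(g)$ for the class of $g$ in the $k$-th partition, so that $C_k(g)\uparrow gM$. With $W=x_{P'_a}\cup y_{\Lambda_g}$, put
\[
f_k(a,g)=\frac{\rho(x_a\mid W)-\rho(x_a\mid W\cup y_{C_k(g)})}{|C_k(g)|}.
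\]

Let $F$ be as in the preceding proof. The mass sent from $o$ to the coset $gM$ is at least $F(\Lambda_g\cup C_k(g))-F(\Lambda_g)$, which converges to $F(\Lambda_g\cup gM)-F(\Lambda_g)$. By Corollary \ref{cor-russo} on $\Gamma/M$, these limits sum to $F(\Gamma)$. Fatou's lemma gives
\[
\liminf_{k\to\infty}\E\sum_gf_k(o,g)\ge\E F(\Gamma).
\]

As before, the mass received by $o$ is at most
\[
\frac{\rho(y_{C_k(o)}\mid y_{\Lambda_o})}{|C_k(o)|}=\frac1{|C_k(o)|}\sum_{g\in C_k(o)}\rho\bigl(y_g\mid y_{\Lambda_g\cup(P_g\cap C_k(g))}\bigr).
\]
By mass transport, the expectation of the right side is $\E\,\rho(y_o\mid y_{\Lambda_o\cup(P_o\cap C_k(o))})$. This decreases to $\E\,\rho(y_o\mid y_{P_o})$ as $k\to\infty$, and \eqref{eq-pinsker} follows.
\end{proof}

\section{\bf Applications: Proof of Theorem \ref{thm-main}}\label{sec-appl}

Let $\Gamma$ be as in Theorem \ref{thm-main}. By Theorems \ref{thm-pivotal} and \ref{thm-pinsker} and Proposition \ref{prop-kernel}, it has a Pinsker order, which we fix.

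For finite $K\subset\Gamma$, the chain rule gives $\rho(y_K)\ge\sum_{g\in K}\rho(y_g\mid y_{P_g})$. Taking expectations and using \eqref{eq-pinsker}, we obtain for every local rank function
\begin{equation}\label{eq-count}
\rho(y_K)\ \ge\ |K|\,\bigl(\rho(x_o)-\rho(x_o\mid y_\Gamma)\bigr).
\end{equation}

\subsection{Entropy of Bernoulli Shifts.}
Let $X$ have law $\lambda^\Gamma$. A countable generating partition defines a process $Y_g=\phi((X_{gk})_{k\in\Gamma})$ with countably many values, from which $X$ can be recovered a.s. We must show that $H(Y_o)\ge H(\lambda)$.

Let $\alpha$ be a measurable function on $L$ with finitely many values, and let $K\subset\Gamma$ be finite. We claim that
\begin{equation}\label{eq-info}
H(\alpha(X_o))-H\bigl(\alpha(X_o)\mid (Y_g)_{g\in K}\bigr)\le H(Y_o).
\end{equation}
We may assume that $Y_o$ has finitely many values. Indeed, merging all but the first $N$ values does not increase the right side, and the left side converges as $N\to\infty$.

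Approximate $Y_o$ in probability by variables $Y_o'$ with values in the same finite set. We may take each $Y_o'$ to be a function of finitely many of the variables $X_g'=\alpha'(X_g)$, where $\alpha'$ has finitely many values and refines $\alpha$. Define $Y_g'$ by translation. The joint entropies of $X'$ and $Y'$ form a local rank function, so \eqref{eq-count} for the set $\{o\}$ gives
\[
H(X_o')-H(X_o'\mid Y')\le H(Y_o').
\]
The left side is the mutual information of $X_o'$ and $Y'$. It is at least the mutual information of $\alpha(X_o)$ and $(Y_g')_{g\in K}$. Hence \eqref{eq-info} holds with $Y'$ in place of $Y$. Entropy is continuous on a fixed finite alphabet, so \eqref{eq-info} holds for $Y$.

Now let $K\uparrow\Gamma$. Since the partition is generating, we get $H(\alpha(X_o))\le H(Y_o)$. The supremum over $\alpha$ proves (E).

The infimum of the entropies of countable generating partitions is an isomorphism invariant, and by (E) it equals $H(\lambda)$. Thus isomorphic Bernoulli shifts have equal base entropies. The converse is the theorem of \cite{S22} quoted in the introduction. \qed

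\subsection{Surjunctivity.}
Let $L$ be finite, and let $\Phi\colon L^\Gamma\to L^\Gamma$ be injective, continuous and equivariant. Let $X$ be i.i.d.\ uniform and put $Y=\Phi(X)$. By compactness, $Y_o$ depends on finitely many coordinates of $X$, and $\Phi$ has a continuous inverse on its image. So the joint entropies form a local rank function, and $H(X_o\mid Y)=0$.

By \eqref{eq-count}, $H((Y_g)_{g\in K})\ge|K|\log|L|$ for every finite $K$. Therefore $(Y_g)_{g\in K}$ is uniform on $L^K$, and the image of $\Phi$ is dense. The image is also compact, so it equals $L^\Gamma$. This proves (S). \qed

\subsection{Stable Finiteness.}
Let $AB=1$ in $M_n(D[\Gamma])$. View the row vectors $D[\Gamma]^n$ as a left vector space over $D$. Associate with $x_g$ the $n$ rows of $g\cdot1$, and with $y_g$ the $n$ rows of $gB$. Let $\rho(U)$ be the dimension of the span of the rows associated with $U$.

This is a rank function with $\rho(x_o)=n$. It is local, because $o$ lies in the support of $gB$ for only finitely many $g$. Since $AB=1$, the rows of the matrices $gB$ span $D[\Gamma]^n$, so $\rho(x_o\mid y_\Gamma)=0$.

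By \eqref{eq-count}, $\rho(y_K)\ge n|K|$ for every finite $K$. Thus the rows of all the matrices $gB$ are linearly independent, which means that $v\mapsto vB$ is injective. Since $(BA-1)B=0$, we conclude that $BA=1$. This proves (F). \qed

\subsection{The Determinant Property.}
We use the notation of Section \ref{sec-dim}. Order $I$ and $J$ lexicographically, first by the Pinsker order on $\Gamma$ and then by the second coordinate. Write $I_{<w}$ and $J_{<z}$ for the pasts of $w\in I$ and $z\in J$.

\begin{lemma}\label{lem-orth}
Let $W$ be a closed invariant subspace of $\ell^2(I)$. Let $(e_z)_{z\in J}$ be pairwise orthogonal vectors in $W$ which depend measurably and equivariantly on the order. Then
\[
\sum_{j=1}^m\P[e_{(o,j)}\ne0]\le\dim_\Gamma W.
\]
If the left side equals $n$, then a.s.\ the vectors span a dense subspace of $\ell^2(I)$.
\end{lemma}

\begin{proof}
Normalize the nonzero vectors, and let $\Pi$ be the projection onto their closed span. By mass transport,
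\[
\sum_j\E\|e_{(o,j)}\|^2=\sum_i\E\sum_{z\in J}\langle e_z,\delta_{(o,i)}\rangle^2=\sum_i\E\|\Pi\delta_{(o,i)}\|^2\le\dim_\Gamma W.
\]
If the sum equals $n$, then $\Pi\delta_{(o,i)}=\delta_{(o,i)}$ a.s.\ for each $i$. By invariance, $\Pi$ is then a.s.\ the identity.
\end{proof}

The lemma holds for all $m$ and $n$, so we may also use it when the two index sets coincide. For $t\ge0$ and $z\in J$, define the prediction error
\[
v_t(z)=\inf\bigl\{\langle(Q+t)c,c\rangle: c\in\delta_z+\ell^2(J_{<z})\bigr\}.
\]
Every such $c$ has $\|c\|\ge1$, and $c=\delta_z$ is allowed. Hence
\begin{equation}\label{eq-v}
v_0(z)+t\le v_t(z)\le\|Q\|+t.
\end{equation}

\begin{lemma}[{\bf Szeg\H{o} Formula}]\label{lem-szego}
For every $t>0$,
\[
\sum_{j=1}^m\E\log v_t(o,j)=\int_{[0,\infty)}\log(s+t)\,d\mu(s).
\]
\end{lemma}

\begin{proof}
For $t>0$, the infimum defining $v_t(z)$ is attained at a unique vector $c_z$, and $(Q+t)c_z$ is orthogonal to $\ell^2(J_{<z})$. If $z'<z$, then $c_{z'}\in\ell^2(J_{<z})$. So the vectors
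\[
e_z=v_t(z)^{-1/2}(Q+t)^{1/2}c_z
\]
are orthonormal. By Lemma \ref{lem-orth}, they a.s.\ form a basis of $\ell^2(J)$. Mass transport and Parseval's identity give
\begin{align*}
\sum_j\E\frac{\|c_{(o,j)}\|^2}{v_t(o,j)}&=\sum_j\E\bigl\|(Q+t)^{-1/2}e_{(o,j)}\bigr\|^2\\
&=\sum_j\E\sum_{z\in J}\bigl\langle e_z,(Q+t)^{-1/2}\delta_{(o,j)}\bigr\rangle^2=\tr\,(Q+t)^{-1}.
\end{align*}
The function $t\mapsto v_t(z)$ is an infimum of affine functions. It is therefore concave, and its derivative is $\|c_z\|^2$ wherever it exists. Integrating the last display shows that the two sides of the claimed identity differ by a constant independent of $t$. By \eqref{eq-v}, both sides equal $m\log t+o(1)$ as $t\to\infty$, so the constant is zero.
\end{proof}

\begin{proof}[{\bf Proof of (D)}]
Let $(X_w)_{w\in I}$ be i.i.d.\ with the law of $\mathrm{Bin}(2k,\frac12)-k$. These variables are centered and integer-valued, with variance $\sigma^2=k/2$. Their entropy $H_k$ satisfies the standard asymptotics
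\begin{equation}\label{eq-bin}
H_k=\tfrac12\log(2\pi\e\sigma^2)+o(1)\qquad\text{as } k\to\infty.
\end{equation}
For $z\in J$, put $Y_z=\sum_wa_z(w)X_w$. This is a finite sum with integer values. Associate $(X_{(g,i)})_{i\le n}$ with $x_g$ and $(Y_{(g,j)})_{j\le m}$ with $y_g$. The joint entropies form a local rank function. By \eqref{eq-pinsker} and the chain rule,
\begin{equation}\label{eq-D}
nH_k\le\sum_j\E H\bigl(Y_{(o,j)}\mid Y_{J_{<(o,j)}}\bigr)+\sum_i\E H\bigl(X_{(o,i)}\mid X_{I_{<(o,i)}},Y\bigr).
\end{equation}
We bound both sums by linear prediction, using that $c\mapsto\sigma^{-1}\sum_wc(w)X_w$ is an isometry from $\ell^2(I)$ into $L^2$.

{\em The second sum.} Let $e_w$ be the component of $\delta_w$ orthogonal to $V+\ell^2(I_{<w})$. These vectors are pairwise orthogonal and lie in $V^\perp$. If $e_w=0$, then $X_w$ is measurable with respect to $Y$ and $X_{I_{<w}}$, so its conditional entropy vanishes. Otherwise that entropy is at most $H_k$. By Lemma \ref{lem-orth}, the second sum in \eqref{eq-D} is at most $(n-r)H_k$.

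{\em The first sum.} The component of $a_z$ orthogonal to all $a_{z'}$ with $z'<z$ has squared norm $v_0(z)$. These components are pairwise orthogonal and lie in $V$. Lemma \ref{lem-orth} gives
\begin{equation}\label{eq-r}
\sum_j\P[v_0(o,j)>0]\le r.
\end{equation}
The mean conditional variance of $Y_z$ given $Y_{J_{<z}}$ is at most $\sigma^2v_0(z)$. In particular, the conditional entropy vanishes if $v_0(z)=0$.

An integer-valued variable of variance $b$ has entropy at most $\frac12\log(2\pi\e(b+\frac1{12}))$. To see this, add an independent uniform variable on $[0,1]$ and use that the Gaussian law maximizes differential entropy at a given variance. Apply this bound conditionally and use Jensen's inequality. With $t=1/(12\sigma^2)$, we obtain in all cases
\[
H(Y_z\mid Y_{J_{<z}})\le\frac12\,\1\{v_0(z)>0\}\log\frac{2\pi\e}{12}+\frac12\log\frac{v_0(z)+t}{t}.
\]
Note that $2\pi\e>12$. By \eqref{eq-r}, \eqref{eq-v} and Lemma \ref{lem-szego}, the first sum in \eqref{eq-D} is thus at most
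\[
\frac r2\log\frac{2\pi\e}{12}+\frac12\int\log\frac{s+t}{t}\,d\mu(s)=\frac r2\log(2\pi\e\sigma^2)+\frac12\int_{(0,\infty)}\log(s+t)\,d\mu(s).
\]

Inserting both bounds into \eqref{eq-D} yields
\[
\frac12\int_{(0,\infty)}\log(s+t)\,d\mu(s)\ \ge\ r\Bigl(H_k-\frac12\log(2\pi\e\sigma^2)\Bigr).
\]
Let $k\to\infty$, so that $t\downarrow0$. The right side tends to $0$ by \eqref{eq-bin}. The left side decreases to $\log\det A$ by monotone convergence. Hence $\det A\ge1$, and the proof of Theorem \ref{thm-main} is complete.
\end{proof}

\subsection{Outlook and Open Questions.}
Our argument gives four consequences of soficity, but it produces no finite approximation of the group.

\begin{question}
Is every countable group with the Haagerup property sofic?
\end{question}

By Theorem \ref{thm-main}, a counterexample could not be detected through the failure of (E), (S), (F) or (D).

A positive answer to the next question would unify Theorem A and Theorem \ref{thm-main}. Proposition \ref{prop-kernel} settles the case of an amenable kernel.

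\begin{question}
Suppose that $\Gamma$ has a sofic normal subgroup whose quotient has the Haagerup property. Does $\Gamma$ satisfy {\rm(E)}?
\end{question}

\end{document}
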